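\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbb{K}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\diamond}{\diamondsuit}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\codeg}{codeg}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\Po}{Po}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title{Exact thresholds for homology and collapsibility\\ of random flag complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the sharp thresholds for almost $d$-collapsibility and for the emergence of $d$th homology in the random flag complex, for every $d\ge2$. This proves a conjecture of Newman. The homology threshold is the same over the integers and over all fields, and below it the $(d-1)$st integral homology group has no torsion. The method also proves the subcritical half of the {\L}uczak--Peled conjecture on torsion in the Linial--Meshulam model.
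\end{abstract}

\section{Introduction}

Erd\H{o}s and R\'enyi \cite{ER} showed that $G(n,c/n)$ contains a cycle with high probability when $c>1$, whereas for $0<c<1$ the limiting probability lies strictly between zero and one. We consider the corresponding transition in the random flag complex $X(n,p)$, whose faces are the cliques of $G(n,p)$.

Kahle \cite{Kahle} found that homology in degree $d$ appears at $p=n^{-1/d+o(1)}$, and Malen \cite{Malen} found the same exponent for $d$-collapsibility. At $p=c/\sqrt[d]{n}$ the complex contains an asymptotically Poisson number of copies of $\diamond_d$, the boundary of the $(d+1)$-dimensional cross-polytope. Newman \cite{Newman} proved that these copies account for all of the $d$th homology when
\[c<\frac{1}{2^{2d+1}d}.\]
For real coefficients he conjectured that they do so up to $c=\sqrt[d]{c_d}$, where $c_d$ is the homology threshold constant of the Linial--Meshulam model. Our main result establishes this for all coefficient fields at once. The constants $c_d$, $\gamma_d$ and the function $g_d$ are defined in Section~\ref{sec:background}.

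\begin{theorem}\label{main}
Fix $d\ge2$ and $c>0$, and let $X\sim X(n,c/\sqrt[d]{n})$.
\begin{enumerate}
\item If $c<\sqrt[d]{c_d}$, then with high probability $H_{d-1}(X;\Z)$ is torsion-free, and the copies of $\diamond_d$ form a basis of $H_d(X;\Z)$ and of $H_d(X;\kk)$ for every field $\kk$. In particular $\beta_d(X;\kk)$ converges in distribution to a Poisson variable with mean
\[\frac{c^{2d(d+1)}}{2^{d+1}(d+1)!}.\]
\item If $c>\sqrt[d]{c_d}$, then $g_d(c^d)>0$ and with high probability every field $\kk$ satisfies
\[\beta_d(X;\kk)=\bigl(g_d(c^d)+o(1)\bigr)\frac{c^{\binom d2}}{d!}\,n^{(d+1)/2}.\]
\end{enumerate}
\end{theorem}

For $d=2$ the Poisson range thus grows from $c<1/64$ to the optimal range $c<\sqrt{c_2}\approx1.66$. In characteristic zero, part (2) follows from Kanazawa's law of large numbers \cite{Kanazawa}, which we use as an input. In the range of part (1), that law gives $\beta_d(X;\Q)=o(n^{(d+1)/2})$.

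Newman obtained his theorem by collapsing. He calls a complex \emph{almost $d$-collapsible} if it collapses to a complex of dimension at most $d$ whose $d$-faces are those of a face-disjoint union of copies of $\diamond_d$. We show that this property is lost at a strictly smaller constant.

\begin{theorem}\label{collapse}
Fix $d\ge2$ and $c>0$, and let $X\sim X(n,c/\sqrt[d]{n})$. If $c<\sqrt[d]{\gamma_d}$, then with high probability $X$ is almost $d$-collapsible. If $c>\sqrt[d]{\gamma_d}$, then with high probability it is not, and indeed every sequence of collapses leaves $\Omega(n^{(d+1)/2})$ faces of dimension $d$.
\end{theorem}

Together the two theorems prove all three parts of \cite[Conjecture 7.1]{Newman}. As observed there, the conjecture implies that with high probability $\pi_1(X(n,c/\sqrt n))$ is free for $c<\sqrt{\gamma_2}\approx1.567$ and is not free for $c>\sqrt{c_2}$.

Our treatment of coefficients also applies to the Linial--Meshulam complex $Y_d(n,p)$, which has a complete $(d-1)$-skeleton and includes each $d$-face independently with probability $p$.

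\begin{theorem}\label{LM}
Fix $d\ge2$ and $0<\lambda<c_d$, and let $Y\sim Y_d(n,\lambda/n)$. With high probability $H_{d-1}(Y;\Z)$ is torsion-free, and the boundaries of $(d+1)$-simplices contained in $Y$ form a basis of $H_d(Y;\kk)$ for every field $\kk$.
\end{theorem}

Linial and Peled \cite{LP} proved the statement about $H_d$ in characteristic zero. {\L}uczak and Peled \cite{LuczakPeled} conjectured that there is no torsion on either side of $c_d$.

\section{Background}\label{sec:background}

In $Y_d(n,\lambda/n)$ the collapsibility threshold is $\lambda=\gamma_d$ \cite{ALLM,AL2}, and the threshold for real homology is $\lambda=c_d$ \cite{AL,LP}. These constants are
\[\gamma_d=\min_{0<x<1}\frac{-\log(1-x)}{x^d},\qquad c_d=\frac{-\log t_*}{(1-t_*)^d},\]
where $t_*$ is the root in $(0,1)$ of $(d+1)(1-t)+(1+dt)\log t=0$. Put $g_d(\lambda)=0$ for $\lambda\le c_d$. For $\lambda>c_d$, let $t$ be the least positive solution of $t=e^{-\lambda(1-t)^d}$ and put
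\[g_d(\lambda)=\lambda t(1-t)^d+\frac{\lambda}{d+1}(1-t)^{d+1}-(1-t).\]
This quantity is positive \cite{LP}.

The arguments for $Y_d(n,p)$ rely on the independence of its $d$-faces. For $d\ge3$ our flag complexes have far more $d$-faces than edges, so the faces can be neither counted nor sprinkled as if they were independent. Recent work in other directions includes Kogan's on collapsibility in multiparameter models \cite{Kogan} and Mehta's on the vanishing of integral homology in denser flag complexes \cite{Mehta}.

\subsection*{Notation and cited results}

Until Section~\ref{sec:LM} we fix $d\ge2$ and $c>0$ and write
\[p=c/\sqrt[d]{n},\qquad \lambda=np^d=c^d,\qquad N=\binom nd p^{\binom d2}=\Theta\bigl(p^{-\binom{d+1}2}\bigr).\]
We let $G\sim G(n,p)$ and let $X$ be its flag complex. The common neighborhood of a vertex set $\rho$ is $\Gamma(\rho)$, with $\Gamma(\emptyset)=[n]$, and $G_\rho$ is the graph induced on it. We abbreviate ``with high probability'' to whp.

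A \emph{ridge} is a $(d-1)$-face, so $N$ is the expected number of ridges. Standard clique counts show that whp the face numbers of $X$ satisfy
\begin{equation}\label{faces}
f_{d-1}=(1+o(1))N,\qquad f_d=\Bigl(\frac\lambda{d+1}+o(1)\Bigr)N,\qquad f_{d-2}+f_{d+1}=o(N).
\end{equation}
A family of $d$-faces is \emph{strongly connected} if it is connected under the relation of sharing a ridge. A \emph{core} is a nonempty family of $d$-faces in which every ridge of a member lies in another member. Unions of cores and strong components of cores are cores, and so is the support of a nonzero $d$-cycle. We write $Z_d$ for the space of $d$-cycles.

Kanazawa states the next result in terms of $\beta_{d-1}$. The form below follows from \eqref{faces} and the identity $\dim Z_d=f_d-f_{d-1}+\beta_{d-1}+O(f_{d-2})$.

\begin{theorem}[{\cite[Theorem 1.3]{Kanazawa}}]\label{LLN}
$\dim Z_d(X;\Q)/N\to g_d(\lambda)$ in probability.
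\end{theorem}

We also need a special case of a deterministic lemma of Newman.

\begin{lemma}[{\cite[Lemma 3.5]{Newman}}]\label{sparse}
A finite flag complex in which every vertex set $U$ spans at most $d|U|$ edges is almost $d$-collapsible.
\end{lemma}

\subsection*{Typical properties of the graph}

\begin{lemma}\label{typical}
There is a constant $D$, and for every $\theta>0$ there is $\eta(\theta)\in(0,\theta]$, such that the following hold whp for any fixed $k$ and $\theta$.
\begin{itemize}
\item[(P1)] Every set of $j\le d-1$ vertices has $(1+o(1))\lambda p^{j-d}$ common neighbors. Every set of $d$ vertices has at most $\log n$.
\item[(P2)] Every vertex set $U$ spans at most $|U|(p|U|+2\log n)$ edges.
\item[(P3)] Every vertex set $U$ with $|U|\le k$ spans at most $d|U|$ edges.
\item[(P4)] If $|\pi|=d-1$, then every $B\subseteq\Gamma(\pi)$ spans at most $D|B|$ edges.
\item[(P5)] If $|\rho|=d-2$, then the following hold in $G_\rho$.
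\begin{itemize}
\item[(a)] If $a,x$ are vertices and $B\not\ni a$ is a set of at most $\eta(\theta)/p$ neighbors of $x$, then at most $\theta/p$ neighbors of $a$ have a neighbor in $B$.
\item[(b)] If $|U|\le\eta(\theta)/p^2$, then at most $\theta|U|/p$ triangles have two or more vertices in $U$.
\end{itemize}
\end{itemize}
\end{lemma}

\begin{proof}
Chernoff's bound gives (P1), and the first moment method gives (P3). A binomial variable with mean at most $m$ exceeds $y$ with probability at most $e^{2m-y}$. Thus a given $U$ violates (P2) with probability at most $n^{-2|U|}$, which suffices for a union bound.

For (P4), take an integer $D\ge\max(e^2\lambda,d^2+1)$. By (P1) only sizes $s=|B|\le2\lambda/p$ matter. The expected number of violations of size $s$ is at most
\[n^{d-1}\Bigl(\frac{e\lambda}{sp}\Bigr)^s\Bigl(\frac{esp}{2D}\Bigr)^{Ds}\le n^{d-1}\Bigl(\frac{sp}{2e\lambda}\Bigr)^{(D-1)s}.\]
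This is at most $n^{-1+o(1)}$ for $s\le\log^2n$ and at most $n^{d-1}e^{-s}$ for larger $s$, so the sum is $o(1)$.

For (P5) we find a constant $M$ such that whp, for all $\rho,a,x$ (allowing $a=x$) and all sets $B\not\ni a$ of neighbors of $x$ in $G_\rho$,
\begin{equation}\label{codeg}
\sum_{b\in B}\codeg_{G_\rho}(a,b)\le M|B|+\frac{\theta}{2p}.
\end{equation}
Reveal the edges meeting $\rho\cup\{a,x\}$. Let $W$ consist of the vertices of $G_\rho$, other than $a$ and $x$, that are adjacent to $a$ or $x$. By (P1) we may assume $|W|\le4\lambda/p$. The sum in \eqref{codeg} is at most $|B|+2e_B$, where $e_B$ counts the edges of $G[W]$ meeting $B$. This count is binomial with mean at most $4\lambda|B|$. For a large constant $M'$, the probability that $e_B>M'|B|+\theta/(4p)$ for some $B\subseteq W$ is therefore at most
\[\bigl(1+e^{8\lambda-M'}\bigr)^{4\lambda/p}e^{-\theta/(4p)}\le e^{-\theta/(8p)}.\]
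A union bound gives \eqref{codeg} with $M=2M'+1$. Set $\eta(\theta)=\theta/(8M)$. Then (a) is immediate. For (b), sum \eqref{codeg} over $a=x\in U$, taking for $B$ the neighbors of $a$ in $U$. The number of triangles is at most $2Me(U)+\theta|U|/(2p)$, and (P2) finishes the proof.
\end{proof}

We record two consequences. By (P1) and (P4), whp every vertex lies in $O(N/n)$ faces of dimension $d$. Also, the graph of $\diamond_d$ is connected and $2d$-regular, so (P3) implies that whp
\begin{equation}\label{copies}
\text{the copies of $\diamond_d$ are vertex-disjoint, and their $d$-faces are maximal in $X$.}
\end{equation}
The number of copies has the Poisson limit in Theorem~\ref{main}, by Bollob\'as's theorem on strictly balanced graphs \cite{Bollobas}; see \cite[Section 2]{Newman}.

\section{Overview of the proof}\label{sec:overview}

The proof rests on four lemmas. The first excludes cores of intermediate size, for every value of $\lambda$.

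\begin{lemma}\label{gap}
There are constants $R,\delta>0$ such that whp every strongly connected core in $X$ has at most $R$ or at least $\delta N$ members.
\end{lemma}

The second decides when large cores are present.

\begin{lemma}\label{corethreshold}
If $\lambda<\gamma_d$, then whp the union of all cores has $o(N)$ members. If $\lambda>\gamma_d$, then whp there is a strongly connected core with at least $\log\log n$ members, all of them maximal faces of $X$.
\end{lemma}

The last two concern cycles. Let $s_\kk(K)$ be the number of $d$-faces of a complex $K$ that lie in the support of some element of $Z_d(K;\kk)$.

\begin{lemma}\label{rank}
With the maximum taken over all fields,
\[\E\max_\kk\bigl|\dim Z_d(X;\kk)-\dim Z_d(X;\Q)\bigr|=O(N/\log n).\]
\end{lemma}

\begin{lemma}\label{support}
If $\lambda<c_d$, then $\max_\kk s_\kk(X)/N\to0$ in probability.
\end{lemma}

We prove these in Sections~\ref{sec:gap}--\ref{sec:support}, after deducing the two theorems on flag complexes.

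\begin{proof}[Proof of Theorem~\ref{main}]
Since $0\le\dim Z_d-\beta_d\le f_{d+1}$, part (2) follows from \eqref{faces}, Theorem~\ref{LLN} and Lemma~\ref{rank}.

Let $\lambda<c_d$. A $d$-cycle over a field or over $\Z$ is the sum of its restrictions to the strong components of its support, and each restriction is a cycle. By Lemmas~\ref{gap} and~\ref{support}, whp every such restriction $z$, over any of these coefficient rings, has at most $R$ faces. The subcomplex induced on the vertices of $z$ is almost $d$-collapsible by (P3) and Lemma~\ref{sparse}. Hence $z$ is homologous to a combination of copies of $\diamond_d$. The classes of these copies are independent by \eqref{copies}.

In particular $\beta_d(X;\F_q)=\beta_d(X;\Q)$ for every prime $q$. By the universal coefficient theorem, $H_{d-1}(X;\Z)$ has no torsion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{collapse}]
A core of maximal faces survives every sequence of collapses, because the first member to be removed would need a free ridge. For $\lambda>\gamma_d$, Lemmas~\ref{gap} and~\ref{corethreshold} provide such a core with at least $\delta N$ members, while the number of copies of $\diamond_d$ is bounded in probability.

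Let $\lambda<\gamma_d$, and let $S_1,\dots,S_m$ be the strong components of the union of all cores. By the same lemmas, whp each has at most $R$ members. The subcomplex $F_i$ induced on the vertices of $S_i$ is then almost $d$-collapsible. Elementary collapses can always be reordered by nonincreasing dimension. So we may first use pairs of faces of dimension at least $d$ to collapse $F_i$ to a complex $F_i'$ of dimension at most $d$. Every core in $F_i'$ survives the remaining collapses, and hence consists of faces of copies of $\diamond_d$.

Say that a face of dimension at least $d$ \emph{belongs to} $S_i$ if all its $d$-faces are in $S_i$. The $d$-faces of a simplex of dimension greater than $d$ form a strongly connected core, so each such simplex belongs to exactly one $S_i$. If a face belongs to $S_i$, then all its cofaces in $X$ belong to $S_i$, and they therefore lie in $F_i$. It follows that those collapses from $F_i$ to $F_i'$ whose faces belong to $S_i$ can be performed in $X$, without interference between different values of $i$.

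Performing them all gives a complex $X'$ of dimension at most $d$. A strongly connected core in $X'$ lies in some $S_i$ and hence in $F_i'$, so it consists of faces of copies of $\diamond_d$. Now collapse free ridges of $X'$ for as long as possible. The remaining $d$-faces, if any, form a core. By \eqref{copies} they are exactly the $d$-faces of the disjoint copies of $\diamond_d$.
\end{proof}

\section{Absence of intermediate cores}\label{sec:gap}

We prove Lemma~\ref{gap} in three steps. We first treat families of logarithmic size. We then count two-dimensional cores in the graphs $G_\rho$ with $|\rho|=d-2$, where edges and triangles are comparable in number. Finally we show that largeness spreads from one such graph to the whole complex.

Call a strongly connected family of $d$-faces \emph{thick} if each member has at least three ridges that lie in other members.

\begin{lemma}\label{thick}
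For every $C$ there is $R$ such that whp every thick family with at most $C\log n$ members has at most $R$ members.
\end{lemma}

\begin{proof}
Consider a strongly connected family with $t$ members, $v$ vertices and $e$ edges, and call $k=e-dv+\binom{d+1}2$ its \emph{excess}. List the members in breadth-first order, and the vertices in order of appearance. For $i>d$ the $i$th vertex has $d+k_i$ earlier neighbors, where $k_i\ge0$ and $\sum k_i=k$. It is the last vertex of at most $\binom{d+k_i}d$ members. Hence
\begin{equation}\label{excess}
t\le v-d+h(k),\qquad\text{where } h(k)=k\tbinom{d+k}d.
\end{equation}
Each new vertex brings $d$ new ridges, so there are at least $d(v-d)\ge d(t-h(k))$ ridges. A thick family has at most $(d+1-\frac32)t$ ridges, and so satisfies $t\le2d\,h(k)$.

It remains to bound the excess by a constant $k_0$. One member adds at most $d$ to the excess, so a family with excess at least $k_0$ has an initial segment with excess in $[k_0,k_0+d)$. We count such segments of length $t$.

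The parents in a breadth-first order form a nondecreasing sequence, which gives at most $4^t$ choices. For each member we also choose a ridge of its parent, and whether its remaining vertex is new. A new vertex contributes a factor $np^d=\lambda$ to the expectation. By \eqref{excess}, at most $h(k_0+d)$ members use an old vertex. The expected number of segments is thus at most
\[\sum_{t\le C\log n}n^{d+1}\bigl(8(d+1)(1+\lambda)\bigr)^t(t+d)^{h(k_0+d)}p^{k_0},\]
which is $o(1)$ for large $k_0$.
\end{proof}

The next count uses heavy and light vertices and steps with few choices, an idea from \cite[Section 4]{ALLM}. A different adaptation of that count to flag complexes appears in \cite[Section 5]{Newman}.

\begin{lemma}\label{twodim}
There is $\delta_0>0$ such that whp the following holds for all $\rho$ with $|\rho|=d-2$. If $H\subseteq G_\rho$ is the graph of a strongly connected two-dimensional core, then $e(H)\le2d\log n$ or $e(H)\ge\delta_0p^{-3}$.
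\end{lemma}

\begin{proof}
Put $\alpha=1/(32D+12)$, and choose $\theta<1/2$ with
\begin{equation}\label{theta}
12\cdot4^5(1+4\lambda)(2\theta)^\alpha\le1/2.
\end{equation}
Let $\eta_1=\eta(\theta)$, $\eta_2=\eta(\eta_1/16)$ and $\delta_0=\eta_1\eta_2/2$.

Fix $\rho$ and reveal $V=\Gamma(\rho)$. We may assume $|V|\le2\lambda/p^2$, and the edges inside $V$ are still independent. Whp $G_\rho$ has maximum degree at most $2\lambda/p$, its vertex neighborhoods satisfy (P4), and it satisfies (P5) for both $\theta$ and $\eta_1/16$. These properties pass to subgraphs, so we need only count graphs $H$ on $V$ that have them.

Let $H$ be such a graph of a strongly connected core, with $r$ edges, where $2d\log n<r<\delta_0p^{-3}$. Call a vertex \emph{heavy} if its degree in $H$ exceeds $\eta_1/p$, and \emph{light} otherwise. An edge is \emph{light} if both its ends are light. A triangle is \emph{bad} if it has at least two heavy vertices. The set $U$ of heavy vertices satisfies
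\[|U|\le2rp/\eta_1\le\eta_2/p^2\le\theta/p^2,\]
so (P5b) shows that $H$ has at most $r/8$ bad triangles.

We build $H$ from a single edge, numbering the edges as they are added. An edge of $H$ is \emph{old} once it has been added, and \emph{new} before that. There are five types of step.
\begin{enumerate}
\item Add a new edge $xy$, where $xa,ay$ are old and $a$ is light.
\item Add a new light edge $xy$, where $xa,ay,xb,by$ are old and $a\ne b$.
\item Add two new edges $xa,ya$, where $xy$ is old and $a$ is heavy.
\item Add a new edge $xy$, where $xa,ay$ are old.
\item Add two new edges $xa,ya$, where $xy$ is old.
\end{enumerate}
The \emph{base} of a step is the latest of the old edges in its description. We always use the lowest available type, and within that type a step with earliest base. By strong connectivity some step is available until all of $H$ is built. Steps of types 1--3 are \emph{cheap}, and the others are \emph{expensive}.

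\begin{claim}
There are at least $\alpha r$ cheap steps.
\end{claim}

\begin{proof}[Proof of claim]
Let $\Psi$ count the light edges of the current graph that lie in at most one of its triangles. At the end $\Psi=0$.

In a step of type 4, every triangle created has a heavy vertex opposite to $xy$, since type 1 is unavailable. So no old light edge gains a triangle. If $xya$ is not bad, then $xy$ is light, and it lies in only one triangle since type 2 is unavailable.

In a step of type 5, the vertex $a$ is light since type 3 is unavailable. The only triangle created is $xya$, since type 4 is unavailable. If $xy$ is light, then $\Psi$ increases by at least $2-1$. If exactly one of $x,y$ is heavy, then $\Psi$ increases by one.

Thus no expensive step decreases $\Psi$, and each one increases it unless its triangle $xya$ is bad. There are at most $r/8$ such exceptions, as different steps complete different triangles.

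Now consider a maximal run of $k$ cheap steps. Let $H_0$ be the graph just before the expensive step preceding the run, or the initial edge if there is no such step. No step of type 1 is available in $H_0$. Let $E'$ be the set of edges added between $H_0$ and the end of the run, so that $|E'|\le2k+2\le4k$.

Suppose a light edge $xy$ of $H_0$ gains a triangle $xyw$ during the run. Then both $xw$ and $yw$ lie in $E'$, for otherwise a step of type 1 was available in $H_0$. By (P4) there are at most $\sum_wD\deg_{E'}(w)\le8Dk$ such edges $xy$. Allowing for the edges of the preceding expensive step, the run lowers $\Psi$ by at most $(8D+2)k$.

So if there are $g$ cheap and $s$ expensive steps in total, then $s\le r/8+(8D+2)g$. Since $r\le1+2s+2g$ and $r\ge4$, we get $g\ge\alpha r$.
\end{proof}

We now count. There are at most $n^2$ initial edges, at most $(n+1)^{2rp/\eta_1}\le2^r$ sets $U$, and at most $6^r$ sequences of types. A step that is available at some time was available at every earlier time when its base was old. Hence, within each type, the numbers of the bases form a nondecreasing sequence. This leaves at most $4^{5r}$ choices for all the bases.

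Given the current graph, the type and the base, we bound the number of possible steps, weighted by a factor $p$ for each edge added.
\begin{itemize}
\item In type 1 we choose a light end of the base and one of its neighbors. The weight is at most $2\eta_1\le2\theta$.
\item In type 2 we may by symmetry call the base $xa$, and we choose which end is $x$. Then $y$ is a neighbor of $a$ that is adjacent to a neighbor $b\ne a$ of the light vertex $x$. By (P5a) the weight is at most $2\theta$.
\item In type 3 the weight is at most $|U|p^2\le\theta$.
\item In types 4 and 5 the weights are at most $4\lambda$ and $2\lambda$.
\end{itemize}
By the claim and \eqref{theta}, the expected number of these graphs $H$ with $r$ edges in $G_\rho$ is at most $n^22^{-r}$. The sum over $\rho$ and over $r>2d\log n$ is $o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{gap}]
Take $R$ from Lemma~\ref{thick} with $C=2dD$, and assume the conclusions of Lemmas~\ref{typical}, \ref{thick} and~\ref{twodim}. Let $S$ be a strongly connected core with more than $R$ members. All implied constants below depend only on $d$ and $\lambda$.

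For $|\rho|=d-2$, a \emph{block at $\rho$} is a strong component of $\{\tau\in S:\rho\subseteq\tau\}$. A block is thick, and deleting $\rho$ from its members gives a strongly connected two-dimensional core in $G_\rho$. If that core has at most $2d\log n$ edges, then by (P4) it has at most $C\log n$ triangles. So every block is either \emph{small}, with at most $R$ members, or \emph{large}, with at least $\frac23\delta_0p^{-3}$ members.

Let $S^-$ be the union of the small blocks, and let $S^+=S\setminus S^-$. Every strong component of $S^-$ has at most $R$ members. Otherwise, adding its blocks one at a time in a connected order would produce a thick family of size in $(R,2R]$. In particular $S^+$ is nonempty.

Let $K$ be the complex generated by $S^+$, and let $\rho\in K$ have $d-2$ vertices. Choose $\tau\in S^+$ containing $\rho$. The block $Q$ at $\rho$ that contains $\tau$ is large. By following a path in $Q$ toward $\tau$, we see that every component of $S^-$ meeting $Q$ shares a ridge with a member of $Q\cap S^+$. Each ridge occurs in at most one component of $S^-$, so
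\[|Q|\le\bigl(1+(d+1)R\bigr)|Q\cap S^+|.\]
Thus $\rho$ lies in $\Omega(p^{-3})$ members of $S^+$.

We next show by downward induction that, for $0\le j\le d-2$, the link in $K$ of every face with $j$ vertices has $\Omega(p^{j-d})$ vertices. For $j=d-2$ the link has $\Omega(p^{-3})$ triangles, so this follows from (P5b) with $\theta=1$. For smaller $j$, the graph of the link has minimum degree $\Omega(p^{j+1-d})$ by induction. If it has $u$ vertices, then (P2) gives $pu+2\log n=\Omega(p^{j+1-d})$, as required.

Choosing the vertices of $\rho$ one at a time, and then a member of $S^+$ containing $\rho$, we obtain
\[|S^+|=\Omega\Bigl(p^{-3}\prod_{j=0}^{d-3}p^{j-d}\Bigr)=\Omega\bigl(p^{-\binom{d+1}2}\bigr)=\Omega(N).\qedhere\]
\end{proof}

\section{Emergence of large cores}\label{sec:trees}

To prove Lemma~\ref{corethreshold} we compare $X$ with the random trees of \cite[Section 3]{ALLM}. A \emph{tree} starts from a single ridge, its root, which has depth zero. It grows by repeatedly choosing one of its ridges $\sigma$ and a new vertex $w$, and adding the simplex $\sigma\cup\{w\}$. This simplex is a \emph{branch at $\sigma$}, and its other $d$ ridges are its \emph{children}. Their depth is one more than that of $\sigma$. The \emph{height} of a tree is the largest depth of a ridge. The $(d+1)$-cliques in the graph of a tree are exactly its branches. A tree in $X$ is \emph{induced} if its graph is an induced subgraph of $G$.

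In a tree of height at most $\ell$, suppose some ridges of depth $\ell$ are marked. Call the marked ridges \emph{supported}. Call a ridge of smaller depth supported if some branch at it has all $d$ children supported. In a \emph{$\mu$-tree} the numbers of branches at the ridges are independent with law $\mu$. If a $\mu$-tree is cut off at depth $\ell$ and marks are placed independently with probability $x$, then its root is supported with probability $\varphi_\mu^\ell(x)$, the $\ell$th iterate of
\[\varphi_\mu(x)=1-\sum_k\mu(k)(1-x^d)^k.\]

We explore $G$ as follows. A \emph{state} consists of a vertex set $A$, a graph on $A$, and a family $\mathcal E$ of $d$-subsets of $A$. To condition on the state is to condition on $G[A]$ being the given graph, and on no member of $\mathcal E$ having a common neighbor outside $A$. To \emph{examine} a ridge $\sigma\subseteq A$ with $\sigma\notin\mathcal E$, we reveal $W=\Gamma(\sigma)\setminus A$ and $G[A\cup W]$. This produces a state on $A\cup W$ with family $\mathcal E\cup\{\sigma\}$. The examination is \emph{clean} if each $w\in W$ has neighborhood exactly $\sigma$ in $G[A\cup W]$.

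\begin{lemma}\label{examine}
Uniformly over states with $|A|\le p^{-1/2}$, an examination is clean with probability $1-o(1)$, and the law of $|W|$ is within $o(1)$ of $\Po(\lambda)$ in total variation.
\end{lemma}

\begin{proof}
Given the state, the neighborhoods in $A$ of the outside vertices are independent of each other and of the edges outside $A$. Each is a $p$-random subset of $A$ conditioned to contain no member of $\mathcal E$. By Harris's inequality it contains $\sigma$ with probability at most $p^d=\lambda/n$. It equals $\sigma$ with probability at least $p^d(1-p)^{|A|}=(1-o(1))\lambda/n$. Finally, the expected number of edges inside $W$ is $O(p)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{corethreshold} for $\lambda<\gamma_d$]
Fix $\ell$, condition on $\sigma$ being a ridge, and examine ridges breadth-first from $\sigma$ to build a tree up to depth $\ell$. Whp all examinations are clean, and the tree converges in law to a $\Po(\lambda)$-tree cut off at depth $\ell$. When they are clean, the tree includes every $d$-face of $X$ that contains one of its ridges of depth less than $\ell$. So if $\sigma$ lies in a member of a core, then the root is supported when all ridges of depth $\ell$ are marked.

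This has probability $\varphi^\ell(1)+o(1)$, where $\varphi(x)=1-e^{-\lambda x^d}$. Since $\lambda<\gamma_d$, we have $\varphi(x)<x$ on $(0,1]$, and hence $\varphi^\ell(1)\to0$. The union of all cores therefore has $o(N)$ ridges whp. Summing (P4) over $\pi$ shows that any family of $d$-faces has at most a constant times as many members as ridges.
\end{proof}

From now on let $\lambda>\gamma_d$. Local convergence alone cannot produce a core. We follow Riordan's approach to the $k$-core of a random graph \cite{Riordan}, which is to look for trees that are overwhelmingly likely to be supported by further trees of the same kind.

Choose $\lambda'\in(\gamma_d,\lambda)$. Let $\mu_0$ be the law of $\min(\Po(\lambda'),M)$, and let $\mu$ be obtained from $\mu_0$ by replacing the value with zero with probability $u$. Then $\varphi:=\varphi_\mu=(1-u)\varphi_{\mu_0}$. For $M$ large and $u$ small we have $\varphi(x)>x$ for some $x$. Since $\varphi(1)<1$, there is a largest fixed point $a_*\in(0,1)$, and $\varphi'(a_*)\le1$. We choose $u$ so that $1/(1-u)$ is not a critical value of the polynomial $\varphi_{\mu_0}(x)/x$, which ensures $\varphi'(a_*)<1$. We can then fix $a\in(0,a_*)$ such that
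\begin{equation}\label{iterate}
\varphi^\ell(a)\to a_*,\qquad\varphi^\ell(1)\to a_*,\qquad(\varphi^\ell)'(a)\to0.
\end{equation}
Any law sufficiently close to $\Po(\lambda)$ stochastically dominates $\mu$.

The \emph{risk} $r_\ell$ of a tree of height at most $\ell$ is the probability that its root is unsupported when the ridges of depth $\ell$ are marked independently with probability $a$.

\begin{lemma}\label{risk}
There is $L$ with $\log\log n\le L=O(\log\log n)$ such that a $\mu$-tree cut off at depth $L$ has $r_L\le e^{-\log^2n}$ with probability at least $a$.
\end{lemma}

\begin{proof}
Call the root \emph{doubly supported} if it is supported and remains so after any one mark is erased. This is an increasing property of the marks. By Russo's formula, the expected number of marked pivotal ridges at depth $\ell$ is $a(\varphi^\ell)'(a)$. So by \eqref{iterate} we can fix $\ell$ for which the root is doubly supported with probability at least $a$. There are at most $b=(dM)^\ell$ ridges of depth $\ell$.

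Suppose $\PP(r_m\le\epsilon)\ge a$. In a tree cut off at depth $m+\ell$, mark the ridges of depth $\ell$ whose subtrees have risk at most $\epsilon$. With probability at least $a$ these marks doubly support the root. In that case the root can fail only if two of the marked subtrees fail. Hence $\PP(r_{m+\ell}\le b^2\epsilon^2)\ge a$.

To start the recursion, note that $\PP(r_m<1)=\varphi^m(1)\to a_*>a$ and
\[\E\bigl[r_m\mathbf 1_{r_m<1}\bigr]=\varphi^m(1)-\varphi^m(a)\to0.\]
Thus some fixed $m$ satisfies $\PP(r_m\le b^{-2}/2)\ge a$. By induction $\PP(r_{m+k\ell}\le b^{-2}2^{-2^k})\ge a$. Take $k=\lceil3\log_2\log n\rceil$ and $L=m+k\ell$.
\end{proof}

Let $\sigma$ be a ridge and let $x\notin\sigma$ be a vertex. A \emph{witness} for $(\sigma,x)$ is an induced tree rooted at $\sigma$ that avoids $x$, has height at most $L$, has $r_L\le e^{-\log^2n}$, and has all its branches maximal in $X$. The pair is \emph{good} if it has a witness.

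\begin{lemma}\label{grow}
Condition on a state with $|A|=n^{o(1)}$, and let $\sigma_1,\dots,\sigma_k\subseteq A$ be distinct ridges not in $\mathcal E$. On an enlarged probability space there are independent events $\mathcal G_1,\dots,\mathcal G_k$, each of probability at least $a$, with the following property. If (P1) and $\mathcal G_i$ hold, then $(\sigma_i,x)$ is good for every $x\in A\setminus\sigma_i$.
\end{lemma}

\begin{proof}
Grow a tree to depth $L$ from each $\sigma_i$ in turn. A clean examination of $\sigma$ offers the branches $\sigma\cup\{w\}$ for $w\in W$, and an unclean one offers none. By Lemma~\ref{examine} the number offered dominates $\mu$. Using extra randomness, keep some of these branches so that the number kept has conditional law exactly $\mu$.

No ridge is examined twice, since each child contains a newly found vertex. If some examination has $|W|>\log n$, then (P1) fails, and we finish the trees abstractly without looking at $G$. The states used therefore have $n^{o(1)}$ vertices throughout.

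We obtain independent $\mu$-trees. Let $\mathcal G_i$ be the event that the $i$th has risk at most $e^{-\log^2n}$. When (P1) holds this tree lies in $X$ and avoids $A\setminus\sigma_i$, and cleanness makes it induced. Its branches are maximal, because a common neighbor of $\sigma\cup\{w\}$ would have made the examination of $\sigma$ unclean.
\end{proof}

A ridge $\sigma'$ of depth $L$ in a witness lies in a unique branch $\sigma'\cup\{x'\}$. Mark $\sigma'$ if $(\sigma',x')$ is good, and call the witness \emph{successful} if these marks support its root.

\begin{lemma}\label{success}
Whp a good pair exists, and every good pair has a successful witness.
\end{lemma}

\begin{proof}
Fix $k\ge2$, and let $J$ count the ordered $k$-tuples of disjoint ridges. Then $\E J\le N^k$, and (P1) implies $J=(1+o(1))N^k$. Let $\mathcal B$ be the event that (P1) holds but no pair is good. Conditioning on each possible tuple and applying Lemma~\ref{grow} gives $\E[J\mathbf 1_{\mathcal B}]\le(1-a)^k\E J$. So $\PP(\mathcal B)\le(1-a)^k+o(1)$ for every $k$, which proves the first assertion.

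Given a witness for $(\sigma,x)$, extend it to a maximal induced tree $T$ that is rooted at $\sigma$, avoids $x$ and has height at most $L$. Let $B$ consist of $x$ and all vertices outside $T$ that are common neighbors of a ridge of $T$ of depth less than $L$. By maximality, each vertex of $B\setminus\{x\}$ is adjacent to a ridge of $T$ and to a further vertex of $T$.

Put $k_0=d^2+1$. We claim that whp $|B|\le k_0$ in all cases. Otherwise choose $k_0$ vertices of $B\setminus\{x\}$, and retain only the branches of $T$ on the paths from the root to their ridges and further neighbors. This leaves a tree with $t\le2k_0L$ branches. The expected number of such configurations is at most
\[n^d\sum_{t\le2k_0L}\bigl(\lambda(dt+1)\bigr)^t\bigl((dt+1)(t+d)np^{d+1}\bigr)^{k_0}=n^{d-k_0/d+o(1)}=o(1).\]

Now fix $\sigma$, $x$ and a set $B\ni x$ with $|B|\le k_0$. For a labeled tree $T$ rooted at $\sigma$, disjoint from $B$ and of height at most $L$, let $\mathcal F_T$ be the following event: $T$ is an induced tree in $X$, and all common neighbors of its ridges of depth less than $L$ lie in $V(T)\cup B$. These events are disjoint, since on $\mathcal F_T$ a breadth-first search from $\sigma$ in $X-B$ recovers $T$. By (P1) we need only consider trees with at most $(d\log n)^{L+1}=n^{o(1)}$ ridges.

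Condition on $\mathcal F_T$ and on the graph induced on $V(T)\cup B$. This is a state, in which $\mathcal E$ consists of the ridges of depth less than $L$. The state determines which branches of $T$ are maximal in $X$, and hence which rooted subtrees of $T$ are witnesses. If there is such a witness, choose one and apply Lemma~\ref{grow} to its ridges of depth $L$. The conditional probability that (P1) holds and the witness is unsuccessful is at most its risk, which is at most $e^{-\log^2n}$. Summing over the disjoint events $\mathcal F_T$, and then over the $n^{O(1)}$ choices of $(\sigma,x,B)$, completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{corethreshold} for $\lambda>\gamma_d$]
Assume the conclusion of Lemma~\ref{success}. For each good pair $(\sigma,x)$, a successful witness contains a rooted subtree $P(\sigma,x)$ that has exactly one branch at each of its ridges of depth less than $L$, and whose ridges of depth $L$ all give good pairs $(\sigma',x')$. Draw an arrow from $(\sigma,x)$ to each of these pairs.

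The resulting finite digraph has positive out-degrees. Choose a strong component with no outgoing arrows. Every pair in it receives an arrow from within it. Let $S$ be the set of all branches of the trees $P(\sigma,x)$ for pairs in this component.

We check that $S$ is a core. A ridge of intermediate depth in $P(\sigma,x)$ lies in two branches of that tree. A ridge $\sigma'$ of depth $L$ lies in $\sigma'\cup\{x'\}$ and in the first branch of $P(\sigma',x')$, which avoids $x'$. The root is a ridge of depth $L$ in one of the trees, because $(\sigma,x)$ receives an arrow. So $S$ is a core of maximal faces, and a strong component containing one of the trees has at least $L$ members.
\end{proof}

\section{Independence of the coefficient field}\label{sec:rank}

We compare the boundary matrix $\partial_d$ with a generic matrix that has the same support. The comparison uses pinning, that is, passing to the quotient by a few random coordinates. This technique was used for sparse random matrices over arbitrary fields by Coja-Oghlan, Erg\"ur, Gao, Hetterich and Rolvien \cite{CEGHR}. The additional observation here is that the faces at a single vertex can do no more than a small amount of further pinning.

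\begin{lemma}\label{onefield}
For large $n$, every field $\kk$ satisfies
\[\E\bigl[\rk_\Q\partial_d-\rk_\kk\partial_d\bigr]\le(d+\lambda)\sqrt p\,N.\]
\end{lemma}

\begin{proof}
Adjoin to $\kk$ an indeterminate $x_{\sigma\tau}$ for each pair $\sigma\subset\tau\subseteq[n]$ with $|\sigma|=d$ and $|\tau|=d+1$. Over this field, consider the vector space with basis $e_\sigma$ indexed by the $d$-subsets of $[n]$. Independently for each $\tau$, let $b_\tau$ be the generic vector $\sum_{\sigma\subset\tau}x_{\sigma\tau}e_\sigma$ with probability $t$, and $\partial\tau$ otherwise.

For $U\subseteq[n]$, let $E_U$ be the span of the $e_\sigma$ with $\sigma\cap U\ne\emptyset$. Let $U$ contain each vertex independently with probability $s$. Define $\mathcal R(s,t)$ to be the expected rank of $\{b_\tau:\tau\in X\}$ modulo $E_U$.

Clearly $\mathcal R(0,0)=\E\rk_\kk\partial_d$. A nonzero rational minor of $\partial_d$ has a nonzero term in its permutation expansion, so the corresponding generic minor is nonzero. Hence $\mathcal R(0,1)\ge\E\rk_\Q\partial_d$. The expected number of ridges meeting $U$ is at most $dsN$, and so
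\begin{equation}\label{pin}
0\le\mathcal R(0,t)-\mathcal R(s,t)\le dsN.
\end{equation}

The derivative of $\mathcal R$ in $t$ is the sum over $\tau$ of the expected change in rank when $b_\tau$ is switched from $\partial\tau$ to the generic vector. Put
\[V_\tau=E_U+\spn\{b_{\tau'}:\tau'\in X,\ \tau'\ne\tau\}.\]
The change is at most one. It is positive only if $\tau\in X$ and, for some $v\in\tau$ and $\sigma=\tau\setminus\{v\}$,
\begin{equation}\label{pivot}
\partial\tau\in V_\tau\qquad\text{and}\qquad e_\sigma\notin V_\tau.
\end{equation}

Fix $\tau$ and $v$, and condition on $\tau\in X$. Say that a set $A\subseteq[n]\setminus\tau$ \emph{freezes} $\sigma$ if
\[e_\sigma\in E_A+\spn\{b_{\tau'}:\tau'\in X,\ v\notin\tau'\}.\]
This property is increasing in $A$. Let $\phi_t(s)$ be its probability when $A$ is an independent $s$-random subset of $[n]\setminus\tau$. Let $U'=U\setminus\tau$, and let $W$ be the set of neighbors of $v$ outside $\tau$.

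Suppose \eqref{pivot} holds. Then $U\cap\sigma=\emptyset$, and $U'$ does not freeze $\sigma$. Apply to the relation $\partial\tau\in V_\tau$ the projection that kills all coordinates containing $v$. It sends $\partial\tau$ to $\pm e_\sigma$, sends $E_U$ into $E_{U'}$, and fixes $b_{\tau'}$ when $v\notin\tau'$. For a face $\tau'\ne\tau$ containing $v$, it sends $b_{\tau'}$ to a multiple of $e_{\tau'\setminus\{v\}}$, which lies in $E_W$. Therefore $U'\cup W$ freezes $\sigma$.

The set $W$ is $p$-random and independent of $U'$, of $X-v$ and of the vectors $b_{\tau'}$. So \eqref{pivot} has conditional probability at most $\phi_t(s+p)-\phi_t(s)$. Since $0\le\phi_t\le1$,
\[\int_0^{\sqrt p}\bigl(\phi_t(s+p)-\phi_t(s)\bigr)\,\mathrm ds\le p.\]
The expected number of pairs $(\tau,v)$ with $v\in\tau\in X$ is $(d+1)\E f_d\le\lambda N$. Integrating over $t\in[0,1]$ and using \eqref{pin}, we get
\[\mathcal R(0,1)-\mathcal R(0,0)\le d\sqrt p\,N+\frac1{\sqrt p}\int_0^{\sqrt p}\bigl(\mathcal R(s,1)-\mathcal R(s,0)\bigr)\,\mathrm ds\le(d+\lambda)\sqrt p\,N.\qedhere\]
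\end{proof}

To treat all primes together we bound the size of the torsion, as Hoffman, Kahle and Paquette do in \cite{HKP}. Let $\tor(K)$ be the order of the torsion subgroup of $H_{d-1}(K;\Z)$. It is the product of the nonzero invariant factors of $\partial_d$, so it divides every nonzero minor of maximal size. Hadamard's inequality gives
\begin{equation}\label{hadamard}
\tor(K)\le(d+1)^{f_d(K)/2}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{rank}]
Only the characteristic of the field matters. For a prime $q$, the difference
\[\Delta_q=\dim Z_d(X;\F_q)-\dim Z_d(X;\Q)=\rk_\Q\partial_d-\rk_{\F_q}\partial_d\]
counts the nonzero invariant factors divisible by $q$. Thus $\Delta_q\ge0$ and $q^{\Delta_q}\le\tor(X)$. By \eqref{hadamard}, $\Delta_q=O(f_d/\log n)$ uniformly for $q>p^{-1/4}$. By Lemma~\ref{onefield}, the sum of $\Delta_q$ over $q\le p^{-1/4}$ has expectation $O(p^{1/4}N)$.
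\end{proof}

\section{Support of the cycle space}\label{sec:support}

A cycle space of small dimension may still have large support. Linial and Peled \cite{LP} overcome this by slightly changing the density of $d$-faces. We change the number of vertices instead, in $d+1$ rounds. The next lemma holds for arbitrary complexes, and its error probability is small enough for a union bound over primes.

\begin{lemma}\label{deletion}
For $\epsilon\in(0,1]$ and $\delta,\Lambda>0$ there are $\zeta,\kappa>0$ such that the following holds for large $n$, any $N>0$ and any field $\kk$. Let $K$ be a complex on $\lfloor(1+\epsilon)n\rfloor$ vertices, each lying in at most $\Lambda N/n$ faces of dimension $d$. Suppose that $\dim Z_d(K;\kk)\le\zeta N$. Then a uniformly random set $A$ of $n$ vertices satisfies
\[\PP\bigl(s_\kk(K[A])>\delta N\bigr)\le e^{-\kappa n}.\]
\end{lemma}

\begin{proof}
For vertex sets $A$ and $\rho$, let $Z(A)_\rho$ be the image of $Z_d(K[A];\kk)$ under restriction to the $d$-faces containing $\rho$. Define
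\[\Phi_j(A)=\sum_{|\rho|=j}\dim Z(A)_\rho\qquad(0\le j\le d+1).\]
Each $\Phi_j$ is nondecreasing in $A$. Moreover $\Phi_0(A)=\dim Z_d(K[A];\kk)$ and $\Phi_{d+1}(A)=s_\kk(K[A])$.

For $v\in A\setminus\rho$, the restriction map $Z(A)_\rho\to Z(A)_{\rho\cup\{v\}}$ is onto, and its kernel contains $Z(A\setminus\{v\})_\rho$. Hence for $j\le d$,
\begin{equation}\label{drop}
\Phi_j(A)-\Phi_j(A\setminus\{v\})\ge w_j(A,v):=\sum_{|\rho|=j,\ v\notin\rho}\dim Z(A)_{\rho\cup\{v\}}.
\end{equation}
We also have
\[\sum_{v\in A}w_j(A,v)=(j+1)\Phi_{j+1}(A),\qquad 0\le w_j(A,v)\le2^d\Lambda N/n.\]

Put $\delta_{d+1}=\delta$ and $\delta_j=\epsilon\delta_{j+1}/(8(d+1))$, and let $\zeta=\delta_0$. Delete uniformly random vertices one at a time, in rounds $j=0,\dots,d$ of $k=\lfloor\epsilon n/(d+1)\rfloor$ deletions each. Suppose $\Phi_j\le\delta_jN$ at the start of round $j$, as is the case for $j=0$. We show that $\Phi_{j+1}\le\delta_{j+1}N$ at the end of the round, except with probability $e^{-\Omega(n)}$.

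If this fails, then $\Phi_{j+1}>\delta_{j+1}N$ throughout the round. So at each deletion $w_j$ has conditional mean at least $\delta_{j+1}N/(2n)$. On the other hand, by \eqref{drop} the $k$ values of $w_j$ sum to at most
\[\delta_jN\le k\delta_{j+1}N/(4n).\]
Their sum thus falls below the sum of their conditional means by at least $k\delta_{j+1}N/(4n)$. By Azuma's inequality this has probability $e^{-\Omega(n)}$, with a constant depending only on $d,\epsilon,\delta,\Lambda$.

After the last round, delete further random vertices until $n$ remain. This cannot increase $\Phi_{d+1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{support}]
The number $s_\kk$ depends only on the characteristic of $\kk$. Choose $\epsilon\in(0,1]$ with $\lambda'=(1+\epsilon)\lambda<c_d$. Let $n'=\lfloor(1+\epsilon)n\rfloor$ and $X'\sim X(n',\sqrt[d]{\lambda'/n'})$. The edge probability of $X'$ is at least $p$, so we may couple the complexes so that $X\subseteq X'[A]$, where $A$ is a uniformly random $n$-set independent of $X'$.

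Whp every vertex of $X'$ lies in $O(N/n)$ faces of dimension $d$. By Theorem~\ref{LLN} and Lemma~\ref{rank}, whp $\max_\kk\dim Z_d(X';\kk)=o(N)$. Lemma~\ref{deletion} with $\kk=\Q$ gives $s_\Q(X)/N\to0$ in probability. This conclusion holds for every parameter below $c_d$, so also $s_\Q(X')/N\to0$ in probability.

Now fix $\delta>0$ and condition on a typical $X'$. If the prime $q$ does not divide $\tor(X')$, then the Smith normal form shows that every cycle in $Z_d(X';\F_q)$ is the reduction of an integral cycle. Therefore
\[s_{\F_q}(X)\le s_{\F_q}(X')\le s_\Q(X')\le\delta N.\]
By \eqref{hadamard}, only $O(N)$ primes divide $\tor(X')$, and they are determined by $X'$. By Lemma~\ref{deletion}, the probability that one of them has $s_{\F_q}(X'[A])>\delta N$ is $O(Ne^{-\kappa n})=o(1)$.
\end{proof}

This completes the proofs of Theorems~\ref{main} and~\ref{collapse}.

\section{Torsion in the Linial--Meshulam model}\label{sec:LM}

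In this section $p=\lambda/n$, $N=\binom nd$ and $Y\sim Y_d(n,p)$. We use two known facts. First, if $\lambda<c_d$, then $\dim Z_d(Y;\Q)=o(N)$ whp \cite{LP}. Second, there is $\delta>0$ such that whp every minimal core in $Y$ with at most $\delta N$ members is the boundary of a $(d+1)$-simplex \cite[Theorem 4.1]{ALLM}.

\begin{proof}[Proof of Theorem~\ref{LM}]
Repeat the proof of Lemma~\ref{onefield}, pinning ridges in place of vertices. That is, let $U$ be an $s$-random family of $d$-sets, and let $E_U=\spn\{e_\sigma:\sigma\in U\}$. Then \eqref{pin} still holds. Given $\tau$ and $v$, let $\Omega$ be the family of $d$-sets that avoid $v$ and differ from $\sigma$. Define freezing for subfamilies $A\subseteq\Omega$ by the same formula, and put
\[U'=U\cap\Omega,\qquad W=\{\sigma'\in\Omega:\sigma'\cup\{v\}\in Y\}.\]
The family $W$ is $p$-random and independent of $U'$ and $Y-v$. The same projection shows that, under \eqref{pivot}, $U'\cup W$ freezes $\sigma$ and $U'$ does not. So Lemma~\ref{onefield} holds for $Y$, and hence so does Lemma~\ref{rank}.

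By Chernoff's bound, whp every vertex lies in $O(N/n)$ faces of dimension $d$. The proof of Lemma~\ref{support} now applies with $Y_d(n',\lambda'/n')$ in place of $X'$. It shows that whp $s_\kk(Y)\le\delta N$ for all fields $\kk$.

By the first moment method, whp the boundaries of $(d+1)$-simplices in $Y$ share no $d$-faces, so they are independent cycles. Choose one $d$-face from each. From any $d$-cycle we can subtract a combination of these boundaries so that the result vanishes on the chosen faces. If the result were nonzero, its support would contain a minimal core with at most $\delta N$ members that is not a simplex boundary, which is impossible. So the simplex boundaries form a basis over every field, and $H_{d-1}(Y;\Z)$ is torsion-free by the universal coefficient theorem.
\end{proof}

\section{Concluding remarks}

Of the three threshold questions that close \cite{Newman}, the one on the fundamental group remains open. We do not know whether $\pi_1(X(n,c/\sqrt n))$ is free for $\sqrt{\gamma_2}<c<\sqrt{c_2}$. In that range our theorems show that the complex has a large core and that the abelianization of its fundamental group is free abelian.

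Newman also raises the possibility of a torsion burst in $X(n,p)$. Theorem~\ref{main} rules out torsion in $H_{d-1}$ at each fixed $c<\sqrt[d]{c_d}$. At and above the threshold, Lemma~\ref{rank} shows only that whp the torsion subgroup is generated by $o(N)$ elements. It would be interesting to know whether it vanishes again for $c>\sqrt[d]{c_d}$, and to describe the two critical windows, which we have not treated.

\end{document}
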